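# Global Néron models and the Néron–Ogg–Shafarevich criterion for groups without unirational subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Overkamp extended the criteria of Néron–Ogg–Shafarevich and Grothendieck to pseudo-abelian varieties over excellent discrete valuation rings. We prove that every smooth connected group without unirational subgroups has a Néron model of finite type over every excellent Dedekind scheme, and that both criteria hold for this model when the group is commutative. The existence statement proves Conjecture II of Bosch–Lütkebohmert–Raynaud, with no hypothesis on residue fields and no use of resolution of singularities. Locally, we remove both "excellent" and "pseudo-abelian" from Overkamp's theorem. We also answer his question on component groups: every finite abelian $p$-group occurs for a pseudo-abelian variety with good reduction.

## 1. Introduction

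Throughout, $S$ is a Dedekind scheme (integral, normal, Noetherian, of dimension one). Its function field $K$ has characteristic $p>0$ and separable closure $K^s$, and $\ell\ne p$ is a prime. A *$K$-group* is a group scheme of finite type over $K$.

A *model* of a smooth $K$-group $G$ is a smooth separated $S$-group scheme of finite type with generic fibre $G$. A *Néron lft-model* is a smooth separated $S$-group scheme $\mathcal G$ with generic fibre $G$ such that $\mathcal G(X)=G(X_K)$ for every smooth $S$-scheme $X$. It is a *Néron model* if it is of finite type.

A smooth connected $K$-group is *pseudo-abelian* if it has no nontrivial smooth connected affine normal subgroup [To]. We write $\operatorname{uni}(G)=1$ if $G$ has no nontrivial smooth connected subgroup that is unirational over $K$. Unirational groups are affine, so pseudo-abelian varieties satisfy this condition.

For a commutative algebraic group $H$ over a field $k$, let $a(H)$, $t(H)$, $u(H)$ be the dimensions of the abelian, toric and unipotent parts of $(H_{\bar k})^0_{\rm red}$. These ranks are additive in exact sequences. We call a model $\mathcal G$ of a commutative group $G$

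* *semistable* at $s\in S$ if $u(\mathcal G_s)=u(G)$;
* *good* at $s$ if all three ranks of $\mathcal G_s$ equal those of $G$.

### Previous results

Let $P$ be pseudo-abelian and let $S$ be the spectrum of an excellent discrete valuation ring. Overkamp's main theorem [O1] says that the Néron model of $P$ is good (resp. semistable) if and only if inertia acts trivially (resp. unipotently) on $T_\ell P$. His terms are *good* and *pseudo-semiabelian reduction*. He shows that good reduction forces the component group $\Phi_P$ to be a $p$-group, and asks whether it forces $\Phi_P=0$.

Over a global base, [O1] leaves even the existence of the Néron model open. This is a case of the following conjecture from 1990.

**Conjecture II** [BLR, §10.3]. *If $S$ is excellent and $G$ is smooth and commutative with $\operatorname{uni}(G)=1$, then $G$ has a Néron model over $S$.*

The conjecture was known in the following cases:

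* $G$ has a regular compactification [BLR, 10.3/5];
* $G$ is the Jacobian of a proper geometrically reduced curve (Overkamp [O2]);
* the closed points of $S$ have perfect residue fields (Overkamp–Suzuki [OS]);
* $G$ is pseudo-abelian and $[K:K^p]<\infty$ (Overkamp [O3], implicit in [OS]).

The companion Conjecture I, on lft-models, is true for perfect residue fields but false in general [OS].

### New results

**Theorem A.** *Let $S$ be excellent, and let $G$ be a smooth connected $K$-group, not necessarily commutative, with $\operatorname{uni}(G)=1$.*

1. *$G$ has a Néron model $\mathcal G$ over $S$. In particular, all but finitely many of its fibres are connected.*
2. *If $G$ is commutative, then $\mathcal G$ is good (resp. semistable) at a closed point $s$ if and only if inertia at $s$ acts trivially (resp. unipotently) on $T_\ell G$.*

*Excellence is necessary: if every pseudo-abelian variety over $K$ has a Néron lft-model over a Dedekind scheme $S$, then $S$ is excellent.*

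Part (1) proves Conjecture II in full. Indeed, connectedness is no restriction, because finite étale groups have Néron models and existence is stable under extensions. In characteristic zero the connected groups in question are abelian varieties.

**Theorem B.** *Let $R$ be any discrete valuation ring with fraction field $K$, and let $G$ be any smooth connected commutative $K$-group. Then $G$ has a good (resp. semistable) model over $R$ if and only if inertia acts trivially (resp. unipotently) on $T_\ell G$. If $G$ has a Néron lft-model, these conditions hold if and only if its identity component is good (resp. semistable).*

**Theorem C.** *Let $R$ be any excellent discrete valuation ring with fraction field $K$.*

1. *Every finite abelian $p$-group is the component group of a pseudo-abelian variety over $K$ with good reduction.*
2. *Every non-proper pseudo-abelian variety $P_0$ has a pseudo-abelian étale cover $P\to P_0$ with $\Phi_P\cong\Phi_{P_0}\times\mathbf Z/p$. Component groups of pseudo-abelian surfaces with good reduction have unbounded order.*

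The main work is Theorem A(1). If a model failed to be a Néron model at infinitely many points, an ultraproduct would give a non-integral point of $G$ over a non-Noetherian valuation ring $V\supset K$. We split this valuation into two stages. The coarse stage has residue field separable over $K$, and Tits's equations for wound groups control it. The fine stage is discrete and geometrically regular over $K$, and Popescu's theorem controls it.

Bouthier–Česnavičius–Scavia [BČS] proved valuative criteria for these groups over geometrically regular *discrete* valuation rings. Our dévissage through Weil restrictions follows their approach. Ultraproducts of completions of function fields were studied in [DF], and their formal smoothness in [Di]. We use no form of resolution of singularities or local uniformization, and in particular nothing from recent preprints on that problem such as [Ti].

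## 2. Results we quote

**(N1)** A model $\mathcal G$ over a discrete valuation ring $R$ is a Néron model if and only if $\mathcal G(R^{sh})=G(K^{sh})$, where $K^{sh}=\operatorname{Frac}R^{sh}$. A model over $S$ is a Néron model if it is one over each local ring. A Néron model over a dense open subset of $S$ glues with local Néron models at the remaining points [BLR, 7.1/1, 1.2/4, 1.4/1].

**(N2)** If $R$ is excellent, $G$ is smooth and commutative, and $G_{K^{sh}}$ contains neither $\mathbf G_a$ nor $\mathbf G_m$, then $G$ has a Néron model over $R$. Semiabelian varieties have Néron lft-models over any $R$, compatibly with strict henselization. An extension of smooth groups with Néron models has a Néron model; commutativity is not required [BLR, 10.2/1, 10.2/2, 10.1/3, 7.5/1].

**(N3)** If $G$ is smooth, connected and commutative with $\operatorname{uni}(G)=1$, then every rational map from a smooth $K$-scheme to $G$ is defined everywhere [BLR, 10.3/1].

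**(N4)** Over a discrete valuation ring, the quotient of a commutative group scheme of finite type by a closed flat subgroup is a separated group scheme of finite type [An, Théorème 4.C]. If $\mathcal Q$ is a separated group scheme of finite type with smooth generic fibre, there is a model $\mathcal G\to\mathcal Q$ of $\mathcal Q_K$ through which every map from a smooth scheme to $\mathcal Q$ factors uniquely. It is called the *group smoothening* [BLR, 7.1/5].

**(W)** A smooth connected unipotent group is *wound* if it contains no $\mathbf G_a$. This property survives separable field extensions. A wound group is an iterated extension of commutative wound groups killed by $p$. Each of the latter is isomorphic to a hypersurface $\sum_j f_j(X_j)=0$ in $\mathbf G_a^n$, where the $f_j$ are additive polynomials with leading terms $c_jX_j^{p^{d_j}}$, and $\sum_j c_jX_j^{p^{d_j}}$ has no nontrivial zero in $K^n$ [CGP, B.1.7, B.1.13, B.3.2, B.3.3].

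**(P)** Every smooth connected group is an extension of a pseudo-abelian variety by a smooth connected affine group. A pseudo-abelian variety is commutative, is an extension of a smooth connected unipotent group by an abelian variety, and stays pseudo-abelian over separable extensions [To, §2]. It also has an affine subgroup scheme, possibly non-smooth, whose quotient is an abelian variety [BLR, 9.2/1].

For a $K$-group $H$, let $H^{\rm sm}$ be the identity component of the Zariski closure of $H(K^s)$. By Galois descent this is a smooth connected $K$-subgroup, and $H^{\rm sm}(K^s)$ has finite index in $H(K^s)$.

## 3. A valuative criterion

Let $V$ be a valuation ring containing $K$, with fraction field $F$. Call $V$ **admissible** if:

* **(V1)** $V$ is strictly henselian;
* **(V2)** $V\otimes_KL$ is a valuation ring for every finite purely inseparable extension $L/K$;
* **(V3)** for some prime ideal $\mathfrak p$, the ring $V/\mathfrak p$ is a discrete valuation ring that is geometrically regular over $K$.

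**Theorem 3.1.** *If $V$ is admissible and $G$ is smooth and connected with $\operatorname{uni}(G)=1$, then $G(V)=G(F)$.*

For the dévissage we use torsors. Call an affine $K$-group $H$ **$V$-complete** if $X(V)=X(F)$ for every fppf $H$-torsor $X$ over $V$. Such torsors are affine $V$-schemes.

**Lemma 3.2.** *An extension of $V$-complete groups is $V$-complete. If $V$ is strictly henselian, a smooth affine group $H$ is $V$-complete if and only if $H(V)=H(F)$.*

*Proof.* Suppose $H'$ and $H/H'$ are $V$-complete. Let $X$ be an $H$-torsor and $x\in X(F)$. The image of $x$ in $X/H'$ extends to a section over $V$. The fibre of $X$ over that section is an $H'$-torsor containing $x$, so $x$ extends.

For the second assertion, torsors under a smooth group over a strictly henselian ring are trivial. ∎

**Lemma 3.3.** *Assume (V2). Every commutative affine $K$-group $H$ with $H(K^s)$ finite is $V$-complete.*

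*Proof.* By Noetherian induction, we may assume that $H\neq1$ and that every proper closed subgroup of $H$ is $V$-complete.

Choose a finite purely inseparable extension $L/K$ over which $(H_{K^{\rm perf}})^0_{\rm red}$ descends to a smooth connected subgroup $M\subset H_L$. The quotient $N=H_L/M$ is finite. By adjunction we get a homomorphism
$$\varphi:H\to\operatorname{Res}_{L/K}N.$$
If $\varphi$ were trivial, then $H_L=M$. So $H$ would be smooth and connected with finitely many $K^s$-points, hence trivial. Therefore $\ker\varphi$ is a proper subgroup, and it is $V$-complete. By Lemma 3.2 it remains to treat $H'=H/\ker\varphi$, which is a closed subgroup of $\operatorname{Res}_{L/K}N$.

Let $X$ be an $H'$-torsor over $V$. Put $V'=V\otimes_KL$, a valuation ring with fraction field $F\otimes_KL$. Let $Y$ be the $N$-torsor over $V'$ obtained from $X_{V'}$ through $H'_L\to N$. The natural map
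$$X\to\operatorname{Res}_{V'/V}Y$$
is a closed immersion, because after an fppf base change trivializing $X$ it becomes the inclusion of $H'$ in $\operatorname{Res}_{L/K}N$.

Since $Y$ is finite over $V'$, we have $Y(V')=Y(F\otimes_KL)$. So every $x\in X(F)$ extends to a $V$-point of $\operatorname{Res}_{V'/V}Y$. As $V\to F$ is injective, this point lies in the closed subscheme $X$. ∎

The next lemma makes no assumption on the value group.

**Lemma 3.4.** *Let $W\supset K$ be a valuation ring whose residue field $k$ is separable over $K$. If $U$ is a wound unipotent $K$-group, then $U(W)=U(\operatorname{Frac}W)$.*

*Proof.* The ring $W^{sh}$ is a valuation ring, its residue field is separable over $K$, and $W^{sh}\cap\operatorname{Frac}W=W$. Since $U$ is affine, we may replace $W$ by $W^{sh}$. By Lemma 3.2 we may then assume that $U$ is a hypersurface as in (W). Put $Q=\sum_jc_jX_j^{p^{d_j}}$.

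We first check that $Q$ has no nontrivial zero in $k^n$. Suppose it has one. Its coordinates, with the inverse of a nonzero coordinate, generate a geometrically reduced $K$-algebra of finite type, which has a $K^s$-point. So $Q$ has a zero $(z_j)$ over a finite Galois extension $K'/K$, with $z_1\ne0$, say. Let $d=\max_j d_j$. For every $\lambda\in K'$, the vector
$$\big(\operatorname{Tr}_{K'/K}(\lambda^{p^{d-d_j}}z_j)\big)_j$$
is a zero of $Q$ in $K^n$. The $p^{d-d_1}$-th powers span $K'$ over $K$, so its first coordinate is nonzero for some $\lambda$. This contradicts (W).

Now let $v$ be the valuation, and suppose that $x=(x_j)\in U(\operatorname{Frac}W)$ is not integral. Then
$$\mu=\min_j p^{d_j}v(x_j)<0.$$
Let $J$ be the set of indices attaining the minimum, and choose $h\in J$ with $d_h$ maximal. Since $v$ is trivial on $K$, every monomial of $\sum_jf_j(x_j)$ has valuation greater than $\mu$, except the leading monomials indexed by $J$.

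For $j\in J$, the element $y_j=x_j/x_h^{p^{d_h-d_j}}$ is a unit of $W$. Dividing the equation of $U$ by $x_h^{p^{d_h}}$ and reducing gives
$$\sum_{j\in J}c_j\bar y_j^{\,p^{d_j}}=0\quad\text{in }k.$$
This is a nontrivial zero of $Q$, a contradiction. ∎

**Lemma 3.5.** *If $V$ is admissible, every smooth connected commutative unipotent group $U$ with $\operatorname{uni}(U)=1$ is $V$-complete.*

*Proof.* By Lemma 3.2 it suffices to show that each $x\in U(F)$ lies in $U(V)$. Put $D=V/\mathfrak p$, with uniformizer $\varpi$ and fraction field $k$. The valuation ring $V_{\mathfrak p}$ has residue field $k$, and $k/K$ is separable by (V3). The group $U$ is wound, so Lemma 3.4 gives $x\in U(V_{\mathfrak p})$. Let $\bar x\in U(k)$ be its reduction.

By (V3) and Popescu's theorem [St, Tag 07GC], $D$ is a filtered colimit of smooth $K$-algebras. Since $k=D[1/\varpi]$, there are a smooth $K$-algebra $C$, a map $C\to D$ and an element $b\in C$ mapping to $\varpi$, such that $\bar x$ comes from $U(C[1/b])$. After passing to a direct factor, $C$ is a domain. As $b\ne0$, we have a rational map $\operatorname{Spec}C\dashrightarrow U$. By (N3) it is a morphism. Hence $\bar x\in U(D)$.

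Finally, $\mathfrak pV_{\mathfrak p}=\mathfrak p$, so $V$ is the preimage of $D$ under $V_{\mathfrak p}\to k$. Since $U$ is affine, $x\in U(V)$. ∎

To remove commutativity we need the following fact. Rosengarten [Ro] proves more generally that unirationality of groups descends through separable extensions.

**Lemma 3.6.** *A smooth connected unipotent $K$-group $U$ has $\operatorname{uni}(U)=1$ if and only if every rational map $\mathbf P^1_{K^s}\dashrightarrow U_{K^s}$ is constant.*

*Proof.* A nontrivial unirational subgroup receives a nonconstant rational map from a line over $K^s$.

Conversely, suppose a nonconstant map exists. Consider all maps from dense open subsets of $\mathbf P^1_{K^s}$ to $U_{K^s}$ that send some $K^s$-point to the identity. They generate a nontrivial smooth connected subgroup. This subgroup is the image of a product of finitely many of the maps and their inverses [Bo, 2.2], so it is unirational. It is Galois stable, and so descends to a subgroup $N\subset U$.

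The derived group of a unirational group is unirational, being the image of a product of commutator maps. So the last nontrivial term $M$ of the derived series of $N$ is commutative, and it is unirational over some finite separable extension $K'/K$. Then $\operatorname{Res}_{K'/K}M_{K'}$ is unirational over $K$ and surjects onto $M$ by the trace. Hence $\operatorname{uni}(U)\neq1$. ∎

**Lemma 3.7.** *If $V$ is admissible, every smooth connected unipotent group $U$ with $\operatorname{uni}(U)=1$ is $V$-complete.*

*Proof.* We use induction on $\dim U$. Let $U\ne1$, and let $Z$ be its scheme-theoretic centre. Since $U$ is nilpotent, $\dim Z>0$.

The group $Z^{\rm sm}$ is $V$-complete by Lemma 3.5. As it is smooth, $Z(K^s)$ surjects onto $(Z/Z^{\rm sm})(K^s)$, which is therefore finite. By Lemmas 3.3 and 3.2, $Z$ is $V$-complete.

Since $U(K^s)$ is schematically dense, $Z_{K^s}$ is the intersection of the centralizers of finitely many points $g_1,\dots,g_r\in U(K^s)$. The map $g\mapsto(gg_jg^{-1})_j$ therefore induces a monomorphism of schemes $(U/Z)_{K^s}\to U_{K^s}^r$. By Lemma 3.6, $\operatorname{uni}(U/Z)=1$. So $U/Z$ is $V$-complete by induction, and Lemma 3.2 applies. ∎

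*Proof of Theorem 3.1.* By (P) there is an exact sequence
$$1\to U\to G\to P\to1\tag{1}$$
with $U$ smooth connected affine and $P$ pseudo-abelian. Tori are unirational, so a maximal $K$-torus of $U$ is trivial. By Grothendieck's theorem on maximal tori, $U$ is unipotent. It is $V$-complete by Lemma 3.7.

Choose an affine subgroup $H_0\subset P$ such that $P/H_0$ is an abelian variety. As $P$ is pseudo-abelian, $H_0^{\rm sm}=1$, so $H_0(K^s)$ is finite. By Lemmas 3.3 and 3.2, the preimage $H\subset G$ of $H_0$ is $V$-complete.

Let $x\in G(F)$. Its image in the proper variety $G/H$ extends to a $V$-point. The pullback of $G\to G/H$ along that point is an $H$-torsor containing $x$. Hence $x\in G(V)$. ∎

## 4. Existence of global Néron models

Let $A$ be an excellent Dedekind domain with fraction field $K$, and let $\mathfrak m_1,\mathfrak m_2,\dots$ be distinct maximal ideals. Let $R_i$ be the strict henselization of $A_{\mathfrak m_i}$, with fraction field $K_i$ and uniformizer $\varpi_i$. Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbf N$, and form the ultraproducts
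$$V=\Big(\prod_iR_i\Big)\big/\mathcal U,\qquad F=\Big(\prod_iK_i\Big)\big/\mathcal U .$$

**Lemma 4.1.** *$V$ is an admissible valuation ring containing $K$, with fraction field $F$.*

*Proof.* By Łoś's theorem, $V$ is a henselian valuation ring with fraction field $F$ and separably closed residue field. This gives (V1). Its maximal ideal is generated by $\varpi=(\varpi_i)$. A nonzero element of $A$ lies in only finitely many $\mathfrak m_i$, so it is a unit in $V$. Thus $K\subset V$.

Put $\mathfrak p=\bigcap_m\varpi^mV$. The elements outside $\mathfrak p$ are exactly the unit multiples of powers of $\varpi$. So $\mathfrak p$ is prime and $V/\mathfrak p$ is a discrete valuation ring.

Let $L/K$ be purely inseparable of finite degree $n$. By excellence, the integral closure $A'$ of $A$ in $L$ is a finite $A$-module. The ring $R_i'=R_i\otimes_AA'$ is free of rank $n$ over $R_i$. It is local, since each element has a $p$-power in $R_i$. It is normal, being a filtered colimit of étale $A'$-algebras. So it is a discrete valuation ring, with ramification index at most $n$ over $R_i$. Let $\varpi'_i$ be a uniformizer.

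Tensoring with the finitely presented module $A'$ commutes with products and filtered colimits. Therefore
$$V':=V\otimes_KL=V\otimes_AA'=\Big(\prod_iR_i'\Big)\big/\mathcal U$$
is a valuation ring. This proves (V2).

The maximal ideal of $V'$ is generated by $\varpi'=(\varpi_i')$, and we have $\varpi'\mid\varpi\mid(\varpi')^n$. Since $V'$ is finite free over $V$,
$$\mathfrak pV'=\bigcap_m\varpi^mV'=\bigcap_m(\varpi')^mV'.$$
So $(V/\mathfrak p)\otimes_KL=V'/\mathfrak pV'$ is a discrete valuation ring. As this holds for every $L$, the ring $V/\mathfrak p$ is geometrically regular over $K$. This proves (V3). ∎

*Proof of Theorem A(1).* Spread $G$ out to a model $\mathcal G$ over a dense affine open subset $\operatorname{Spec}A\subset S$. We claim that $\mathcal G$ is a Néron model at all but finitely many closed points.

If not, (N1) gives distinct maximal ideals $\mathfrak m_i$ and points
$$x_i\in\mathcal G(K_i)\smallsetminus\mathcal G(R_i).$$
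For a separated $A$-scheme of finite type, taking points commutes with ultraproducts of local $A$-algebras. For an affine scheme this holds because it is defined by finitely many equations. The general case follows from a finite affine cover, since a point over a local ring factors through one member of the cover.

So $(x_i)$ defines a point of $\mathcal G(F)\smallsetminus\mathcal G(V)$. As $K\subset V$, this set is $G(F)\smallsetminus G(V)$, which is empty by Lemma 4.1 and Theorem 3.1. This proves the claim.

By (N1), it remains to find a Néron model over each local ring of $S$. In (1) the group $U$ is wound. So $G$ is an iterated extension of commutative wound groups and a pseudo-abelian variety. By (W) and (P), none of these contains $\mathbf G_a$ or $\mathbf G_m$ over $K^{sh}$. Now (N2) gives the local Néron models.

Finally, a model of finite type with geometrically connected generic fibre has connected fibres over a dense open subset. ∎

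*Proof that excellence is necessary.* Let $\operatorname{Spec}A\subset S$ be a nonempty affine open subset, and let $L/K$ be finite and purely inseparable. Choose an elliptic curve $E$ over $\mathbf F_p$ and a basis of $\operatorname{Lie}E$. The group $P=\operatorname{Res}_{L/K}E_L$ is smooth and connected [CGP, A.5.9]. By adjunction it receives no nontrivial homomorphism from a smooth connected affine group, so it is pseudo-abelian.

Let $\mathcal P$ be its Néron lft-model over $A$. Then $\operatorname{Lie}\mathcal P$ is a finitely generated $A$-submodule of $\operatorname{Lie}P=L$.

Let $C\subset L$ be a finite $A$-subalgebra with fraction field $L$. It is locally free over $A$, and $\operatorname{Res}_{C/A}E_C$ is a model of $P$ with Lie algebra $C\subset L$. The Néron mapping property gives $C\subset\operatorname{Lie}\mathcal P$. The integral closure of $A$ in $L$ is the union of these $C$, so it is finite over $A$.

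A normal Noetherian domain with this property for every purely inseparable $L$ is Japanese, and a Japanese Dedekind domain is excellent (see [EGA, §§7.6–7.8]). ∎

## 5. The reduction criteria

We prove Theorem B. Theorem A(2) follows by applying it to the local rings of $S$. Let $\kappa$ be the residue field of $R$, and let $I=\operatorname{Gal}(K^s/K^{sh})$.

**Lemma 5.1.** *Let $\mathcal G$ and $\mathcal H$ be models over $R$ of smooth connected commutative groups $G$ and $H$.*

1. *We have $2a(\mathcal G_\kappa)+t(\mathcal G_\kappa)\le\operatorname{rk}(T_\ell G)^I$.*
2. *If a homomorphism $f:\mathcal G\to\mathcal H$ is injective on $G[\ell]$, then $a(\mathcal G_\kappa)\le a(\mathcal H_\kappa)$ and $t(\mathcal G_\kappa)\le t(\mathcal H_\kappa)$.*

*Proof.* The scheme $\mathcal G[\ell^n]$ is étale and separated over $R$. Hence
$$\mathcal G[\ell^n](\kappa^s)\cong\mathcal G[\ell^n](R^{sh})\hookrightarrow G[\ell^n](K^s)^I .$$
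Passing to the limit gives (1). These maps are functorial, so in (2) the kernel of $f_\kappa$ has no $\ell$-torsion. Its abelian and toric ranks therefore vanish, and (2) follows by additivity. ∎

**Step 1: reduction to a semiabelian variety.** Choose a power $q$ of $p$ that kills the unipotent part of $G_{\bar K}$, and let $B$ be the image of $[q]:G\to G$. Then $B$ is semiabelian, because geometrically it is a quotient of a semiabelian variety. The group $G/B$ is smooth, connected and killed by $q$, so it is unipotent. Thus
$$a(B)=a(G),\qquad t(B)=t(G),\qquad T_\ell B=T_\ell G.$$
Let $\mathcal B$ be the identity component of the Néron lft-model of $B$.

For any model $\mathcal G$ of $G$, the map $[q]:G\to B$ extends to $\mathcal G^0\to\mathcal B$. By Lemma 5.1,
$$a(\mathcal G_\kappa)\le a(\mathcal B_\kappa),\qquad t(\mathcal G_\kappa)\le t(\mathcal B_\kappa).\tag{2}$$
In particular $u(\mathcal G_\kappa)\ge u(G)$. For pseudo-abelian $G$ we have $t(G)=0$, so this also shows that our definitions agree with those of [O1].

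Call $\mathcal G$ *large* if the inclusion $B\subset G$ extends to $\mathcal B\to\mathcal G$. For a large model, Lemma 5.1 gives equality in (2). The identity component of a Néron lft-model is large.

Large models exist even when Néron lft-models do not. The group $H=G[q]$ is affine, being an extension of a subgroup of $G/B$ by the finite group $B[q]$. Let $\mathcal H$ be its schematic closure in $\mathrm{GL}_{n,R}$, for some faithful representation of $H$. Since $[q]$ is surjective on $B$, the sum map $B\times H\to G$ is surjective. It is faithfully flat because $G$ is smooth.

Let $\mathcal Q$ be the quotient of $\mathcal B\times\mathcal H$ by the schematic closure of the kernel of this sum map. It has generic fibre $G$. By (N4), its group smoothening is a model of $G$ to which $\mathcal B\to\mathcal Q$ lifts. This model is large.

A model $\mathcal G$ is semistable exactly when $a(\mathcal G_\kappa)+t(\mathcal G_\kappa)=\dim B$, and then both inequalities in (2) are equalities. So if some model of $G$ is semistable (resp. good), then so is $\mathcal B$. Conversely, if $\mathcal B$ is semistable (resp. good), then so is every large model. It remains to prove the criteria for $\mathcal B$.

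**Step 2: the semiabelian case.** This case is classical, and we deduce it from the criteria for abelian varieties [BLR, 7.4/5, 7.4/6]. We may assume that $R$ is strictly henselian. Write $0\to T\to B\to A\to0$ with $T$ a torus and $A$ an abelian variety. The corresponding sequence of Tate modules is exact.

Suppose that $I$ acts unipotently on $T_\ell B$. Its action on $T_\ell T$ has finite image, so it is trivial and $T$ is split. Moreover $A$ has semiabelian reduction, and good reduction if $I$ acts trivially.

Write $\mathcal N(\cdot)$ for Néron lft-models. Since $T$ is split and $\mathcal N(A)$ is regular, the $T$-torsor $B\to A$ extends to a Zariski torsor over $\mathcal N(A)$. By the mapping property, $\mathcal N(B)\to\mathcal N(A)$ then has Zariski local sections. Its kernel is therefore smooth, and it is $\mathcal N(T)$. As $\mathcal N(T)^0$ is a split torus, $\mathcal B$ is semistable, and good if $I$ acts trivially.

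Conversely, if $\mathcal B$ is good, Lemma 5.1(1) shows that $(T_\ell B)^I$ has full rank. So $I$ acts trivially.

Finally, suppose that $\mathcal B$ is semistable. Let $\mathcal A$ be its quotient by the schematic closure of $T$. This is a model of $A$ with semiabelian fibres, so it is the identity component of the Néron model [BLR, 7.4/3]. Hence $I$ acts unipotently on $T_\ell A$, and the mapping property gives
$$\operatorname{rk}(T_\ell A)^I=2a(\mathcal A_\kappa)+t(\mathcal A_\kappa)\le\dim A+a(\mathcal B_\kappa).$$
By Lemma 5.1(1), $\operatorname{rk}(T_\ell B)^I\ge\dim B+a(\mathcal B_\kappa)$. Subtracting gives $\operatorname{rk}(T_\ell T)^I\ge\dim T$. So $I$ acts trivially on $T_\ell T$, and unipotently on $T_\ell B$. ∎

## 6. Component groups

Let $R$ be an excellent discrete valuation ring with uniformizer $\pi$ and residue field $\kappa$. Let $W_n$ be the group of Witt vectors of length $n$.

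**Lemma 6.1.** *Let $P_0$ be pseudo-abelian, and let $f:P_0\to W_n$ be a surjective homomorphism. There is an étale isogeny $P\to P_0$ of degree $p^n$ such that $P$ is pseudo-abelian and $\Phi_P\cong\Phi_{P_0}\times\mathbf Z/p^n$.*

*Proof.* Let $\mathcal P_0$ be the Néron model of $P_0$. It is quasi-compact, so the coordinates $f_0,\dots,f_{n-1}$ of $f$ lie in $\mathcal O(\mathcal P_0)[1/\pi]$. For $N$ large and any $c\in\pi^NR$, the Teichmüller multiple
$$[c]f=(cf_0,\;c^pf_1,\;\dots,\;c^{p^{n-1}}f_{n-1})$$
extends to a homomorphism $\mathcal P_0\to W_{n,R}$ that vanishes on the special fibre.

Pull back the isogeny $\mathrm{Frob}-1:W_n\to W_n$ along this homomorphism. We get a finite étale homomorphism $\mathcal P\to\mathcal P_0$ with kernel $\mathbf Z/p^n$, and
$$\mathcal P_\kappa\cong\mathcal P_{0,\kappa}\times\mathbf Z/p^n .$$
Since $\mathcal P$ is finite over $\mathcal P_0$, we have $\mathcal P(R^{sh})=\mathcal P(K^{sh})$. By (N1), $\mathcal P$ is the Néron model of $P=\mathcal P_K$. Any smooth connected affine subgroup of $P$ maps trivially to $P_0$, so it is trivial. It remains to choose $c$ so that $P$ is connected.

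Suppose that $P$ is disconnected. Since $P^0$ surjects onto $P_0$, it meets $\mathbf Z/p^n$ in a subgroup of $p\mathbf Z/p^n$. The first Witt coordinate on $P^0$ therefore descends to a homomorphism $g:P_0\to\mathbf G_a$ with
$$g^p-g=cf_0 .$$

Let $\Sigma\subset K$ be the additive group of all $c$ for which such a $g$ exists. The homomorphism $g$ is unique, because $P_0$ is connected. Restricting it gives an additive map from $\Sigma$ to the finite group $\operatorname{Hom}(\ker f_0,\mathbf Z/p)$.

This map is injective. Indeed, if $g$ vanishes on $\ker f_0$, then $g=h\circ f_0$ for an additive polynomial $h$ with $h(X)^p-h(X)=cX$. Comparing degrees gives $h=0$ and $c=0$. So $\Sigma$ is finite, and any $c\in\pi^NR\smallsetminus\Sigma$ works. ∎

*Proof of Theorem C(1).* By taking products, it suffices to realize $\mathbf Z/p^n$. Let $E/\mathbf F_p$ be an ordinary elliptic curve. The ring $R'=R[\pi^{1/p^n}]$ is a discrete valuation ring; let $L$ be its fraction field.

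The pseudo-abelian variety $P_0=\operatorname{Res}_{L/K}E_L$ has Néron model $\operatorname{Res}_{R'/R}E_{R'}$. The special fibre is connected [CGP, A.5.9], so $\Phi_{P_0}=0$.

Put $U=P_0/E_K$. We have $L\otimes_K\bar K\cong\bar K[\varepsilon]/(\varepsilon^{p^n})$, and the formal group of $E_{\bar K}$ is multiplicative. Hence
$$U(\bar K)\cong1+\varepsilon\,\bar K[\varepsilon]/(\varepsilon^{p^n}).$$
So $U$ is a smooth connected unipotent group of exponent exactly $p^n$.

Over $K^{\rm perf}$, the group $U$ embeds in some $W_m^r$ [DG, V, §1, 2.5]. Its image in one of the factors has exponent $p^n$. The smooth connected subgroups of $W_m$ are defined by the vanishing of an initial segment of coordinates. Indeed, such a subgroup either lies in the kernel $W_{m-1}$ of the first coordinate, or surjects onto $W_m/pW_m$ on geometric points and so equals $W_m$. Thus $U_{K^{\rm perf}}$ surjects onto $W_n$.

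This surjection is defined over $K^{1/p^j}$ for some $j$. It therefore gives a surjection $U^{(p^j)}\to W_n$ over $K$. Composing with $P_0\to U$ and the relative Frobenius of $U$ gives a surjection $P_0\to W_n$.

Lemma 6.1 now yields a pseudo-abelian variety $P$ with $\Phi_P\cong\mathbf Z/p^n$. Its Tate module $T_\ell P\cong T_\ell E_K$ is unramified, so $P$ has good reduction. ∎

*Proof of Theorem C(2).* By (P), a non-proper pseudo-abelian variety has a nontrivial smooth connected unipotent quotient. It therefore surjects onto $\mathbf G_a=W_1$, and Lemma 6.1 applies.

For surfaces we start from a construction in [To, §6]. Let $E/\mathbf F_p$ be a supersingular elliptic curve, so that $\alpha_p\subset E$. Let
$$H=\{x^p+\pi y^p=0\}\subset\mathbf G_a^2.$$
The coordinate $y$ makes $H$ an extension of $\mathbf G_a$ by $\alpha_p$. The pushout $P_0=(E_K\times H)/\alpha_p$ is an extension of $\mathbf G_a$ by $E_K$, so it is a smooth connected non-proper surface.

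A smooth connected affine subgroup of $P_0$ lies in $H=\ker(P_0\to E_K/\alpha_p)$. It is trivial because $H(K^s)=0$. So $P_0$ is pseudo-abelian.

Applying Lemma 6.1 $r$ times gives a pseudo-abelian surface with component group $\Phi_{P_0}\times(\mathbf Z/p)^r$. Its Tate module is $T_\ell E_K$, so it has good reduction. ∎

Together with Overkamp's result that $\Phi_P$ is a $p$-group, Theorem C(1) determines exactly which finite groups occur under good reduction. Dimension two is minimal in C(2), since one-dimensional pseudo-abelian varieties are elliptic curves.

## References

* **[An]** S. Anantharaman, *Schémas en groupes, espaces homogènes et espaces algébriques sur une base de dimension 1*, Bull. Soc. Math. France, Mém. 33 (1973), 5–79.
* **[BČS]** A. Bouthier, K. Česnavičius, F. Scavia, *Generically trivial torsors under constant groups*, arXiv:2505.00505.
* **[BLR]** S. Bosch, W. Lütkebohmert, M. Raynaud, *Néron Models*, Springer, 1990.
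* **[Bo]** A. Borel, *Linear Algebraic Groups*, 2nd ed., Springer, 1991.
* **[CGP]** B. Conrad, O. Gabber, G. Prasad, *Pseudo-reductive Groups*, 2nd ed., Cambridge Univ. Press, 2015.
* **[DF]** P. Dittmann, A. Fehm, *On the existential theory of the completions of a global field*, arXiv:2401.11930.
* **[DG]** M. Demazure, P. Gabriel, *Groupes algébriques*, Masson, 1970.
* **[Di]** P. Dittmann, *Existential theories of henselian valued fields under a formal smoothness assumption*, arXiv:2602.20736.
* **[EGA]** A. Grothendieck, *Éléments de géométrie algébrique IV, seconde partie*, Publ. Math. IHÉS 24 (1965).
* **[O1]** O. Overkamp, *Néron models of pseudo-Abelian varieties*, Rend. Sem. Mat. Univ. Padova 152 (2024), 83–116; arXiv:2003.03764.
* **[O2]** O. Overkamp, *On Jacobians of geometrically reduced curves and their Néron models*, arXiv:2110.00545.
* **[O3]** O. Overkamp, *On Bosch–Lütkebohmert–Raynaud's Conjecture I*, arXiv:2409.13599.
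* **[OS]** O. Overkamp, T. Suzuki, *Existence of global Néron models beyond semi-abelian varieties*, arXiv:2310.14567.
* **[Ro]** Z. Rosengarten, *Rigidity and unirational groups*.
* **[St]** *The Stacks Project*.
* **[Ti]** C. Tian, *Resolution of singularities in positive characteristic: Frobenius–Hasse towers and exceptional-history descent*, arXiv:2608.20066.
* **[To]** B. Totaro, *Pseudo-abelian varieties*, Ann. Sci. Éc. Norm. Supér. (4) 46 (2013), 693–721.
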